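\documentclass{amsart}
\usepackage{amssymb,latexsym,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\idp}{{\mathfrak{p}}}
\newcommand{\ida}{{\mathfrak{a}}}
\newcommand{\idb}{{\mathfrak{b}}}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title[Imaginary quadratic number fields with large exponent]
{Imaginary quadratic number fields with class groups of large exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $E(D)$ be the exponent of the class group of the imaginary quadratic
  field of discriminant $D$. We show that the bound
  $E(D)\gg\log|D|/\log\log|D|$ of Boyd, Kisilevsky and Weinberger can be
  improved by any constant factor, with a power saving in the number of
  exceptions. We prove $E(D)>(\log|D|)^{3/2-\varepsilon}$ outside a set so
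  thin that the result covers almost all prime discriminants. We also
  construct infinitely many fields with $E(D)\gg(\log|D|)^3$. The proofs use
  no hypothesis on zeros of $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $D<0$ is a fundamental discriminant, $\Cl(D)$ is the ideal class
group of $K=\Q(\sqrt D)$, and $E(D)$ is the least positive integer which
annihilates $\Cl(D)$. In \cite{BoKi} and \cite{We} the estimate
\begin{equation}\label{bkw}
  E(D)\gg\frac{\log|D|}{\log\log|D|}
\end{equation}
is deduced from the extended Riemann hypothesis. Finiteness for the exponents
$2^r$, $3\cdot2^r$ and $5$ is proved unconditionally in \cite{HB2}. The fields
with $E(D)\leq8$ and $|D|\leq3.1\cdot10^{20}$ are listed in \cite{EKN}. The
zero-free half-plane announced in \cite{Op} makes \eqref{bkw} unconditional,
and so does the proof of the Riemann hypothesis for Dirichlet $L$-functions
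described in \cite{Ba}. Each exponent then occurs only finitely often, and the
remaining question is how fast $E(D)$ grows.

The heuristics of \cite{CL} suggest that $E(D)$ is usually $|D|^{1/2+o(1)}$.
Far less is known. The bound \eqref{bkw} rests on the fact that an ideal above
a split prime $p$ has order at least $\log(|D|/4)/\log p$. The same is true of
\cite{Pa}, where \eqref{bkw} is proved for almost all $D$. This argument cannot
go beyond $\log|D|$, however much is known about small split primes. The
corresponding difficulty for Pell's equation is studied in \cite{Ho}.

In this note we pass this limit by comparing generators of principal ideals in
many fields at once. Our main result is the following.

\begin{theorem}\label{th1}
Let $0<\varepsilon<1/2$, let $X\geq X_0(\varepsilon)$, and let
$1\leq\kappa\leq(\log X)^{1/2-\varepsilon}$. Then the number of $D$ with
$$|D|\leq X\quad\mbox{and}\quad E(D)\leq\kappa\,\frac{\log X}{\log\log X}$$
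is at most $X^{1-10^{-6}\varepsilon/\kappa^2}$.
\end{theorem}

For fixed $\kappa$ this saves a power of $X$. At the other end of the range we
obtain a larger power of the logarithm.

\begin{theorem}\label{th2}
Let $0<\varepsilon<1/2$ and $X\geq X_1(\varepsilon)$. With at most
$X\exp(-(\log X)^\varepsilon)$ exceptions, all $D$ with $|D|\leq X$ satisfy
$$E(D)>(\log X)^{3/2-\varepsilon}.$$
In particular, $E(-q)>(\log q)^{3/2-\varepsilon}$ for almost all primes
$q\equiv3\bmod4$, and the series $\sum_D 1/(|D|\,E(D))$ converges.
\end{theorem}

Apart from $D=-4$ and $D=-8$, the discriminants $-q$ are exactly those of odd
exponent. Genus theory provides no nontrivial classes for them.

For special fields we get more.

\begin{theorem}\label{th3}
There is a constant $c_0>0$ such that $E(D)\geq c_0(\log|D|)^3$ for infinitely
many $D$.
\end{theorem}

These results fall short of what is expected. We do not reach a power of $|D|$,
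and we do not improve \eqref{bkw} for every single $D$.

Theorem \ref{th1} is proved as follows. If an ideal above a split prime $p$ has
order dividing $m$, then $x^2+|D|y^2=4p^m$ for some integers $x,y$, and $x/y$
is a very good $p$-adic approximation to $\sqrt D$. We let $D$ run through a
short progression whose difference is a high power of $p$. In Section
\ref{secdet} we show that all these fractions $x/y$ are values of one rational
function of small degree. In Section \ref{secsieve} we show that one function
can serve only few $D$. Section \ref{secproof} combines the two steps, and
Section \ref{secdirect} contains the proof of Theorem \ref{th3}.

The first step is an instance of the determinant method of \cite{BoPi}, in the
$p$-adic form of \cite{HB1}. Related determinants are used in \cite{Hu} to
count rational points close to a curve. The count of small ideals in Theorem
\ref{th3} is the idea behind the real quadratic fields of regulator
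$\gg(\log D)^3$ in \cite{Ya}. Pairs of relations like ours are used in
\cite{Le} to produce torsion points on Jacobians.

\section{Some preliminary estimates}

We begin with the classical observation of \cite{BoKi} and \cite{We}, in the
two forms which we need.

\begin{lemma}\label{lemsplit}
{\rm (a)} Let $\idp$ lie above an odd split prime $p$, and let $\idp^m$ be
principal, where $m\geq1$. Then a generator $(x+y\sqrt D)/2$ satisfies
$x^2+|D|y^2=4p^m$ and $p\nmid x$.

{\rm (b)} Let $\idp_1,\ldots,\idp_k$ lie above distinct split primes. Then the
integral ideals $\idp_1^{e_1}\cdots\idp_k^{e_k}$ of norm less than
$\sqrt{|D|}/2$ lie in distinct classes.
\end{lemma}

\begin{proof}
(a) The equation follows by taking norms. If $p\mid x$, then also $p\mid y$.
Hence $\overline\idp$ divides $\idp^m$, which is false.

(b) Suppose that two such ideals $\ida,\idb$ are equivalent. Then
$\ida\overline\idb$ has a generator of norm less than $|D|/4$, which must be
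rational. Thus $\ida\overline\idb=\overline\ida\idb$, and unique factorization
gives $\ida=\idb$.
\end{proof}

We use the large sieve in the following form, see \cite[Theorem 7.14]{IK}.

\begin{lemma}\label{lemls}
Let $T$ be a subset of a set of $N$ consecutive integers. Suppose that for each
prime $s$ in a set $P$ there are $\rho(s)<s$ residue classes modulo $s$ which
do not meet $T$. Then
$$|T|\leq\frac{2N}{G},\qquad
  G=\sum_q\prod_{s\mid q}\frac{\rho(s)}{s-\rho(s)},$$
where $q\leq\sqrt N$ runs through the squarefree products of primes in $P$.
\end{lemma}

The next lemma follows Linnik's argument for the least quadratic non-residue.

\begin{lemma}\label{lemlinnik}
For large $X$ there are at most $X^{3/4}$ discriminants $D$ with $|D|\leq X$
for which no odd prime $p\leq(\log X)^4$ splits.
\end{lemma}

\begin{proof}
Put $z=(\log X)^4$ and $N=\lfloor X\rfloor$. We apply Lemma \ref{lemls} to the
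numbers $|D|$, with $P$ the set of odd primes up to $z$ and $\rho(s)=(s-1)/2$.
Then $\rho(s)/(s-\rho(s))\geq1/2$ and $|P|\geq z/(2\log z)$. Let
$k=\lfloor\log N/(2\log z)\rfloor$. The products of $k$ primes give
$$G\geq2^{-k}\binom{|P|}{k}\geq\left(\frac{|P|}{2k}\right)^k
  \geq\left(\frac{z^{3/4}}2\right)^k=X^{3/8+o(1)}.$$
So the number in question is at most $X^{5/8+o(1)}$.
\end{proof}

For a polynomial $F$ let $\|F\|$ be the sum of the absolute values of its
coefficients. If $F_1$ divides $F\neq0$ in the ring of integer polynomials,
then by \cite{Mi}
\begin{equation}\label{mignotte}
  \|F_1\|\leq2^{\deg F}\|F\|.
\end{equation}
We also need Weil's bound \cite[Theorem 5.41]{LN}. If $s$ is an odd prime and
$F$ is non-constant and without multiple roots modulo $s$, then
\begin{equation}\label{weil}
  \left|\sum_{n\bmod s}\left(\frac{F(n)}s\right)\right|\leq(\deg F)\sqrt s.
\end{equation}

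\section{Using a $p$-adic determinant}\label{secdet}

In this section and the next, $p$ is an odd prime, $\lambda$ and $H$ are
positive integers, and $n_0$ is a positive integer prime to $p$. We consider
the progression
$$n_t=n_0+p^\lambda t,\qquad t=0,1,\ldots,H-1.$$

\begin{lemma}\label{lemdet}
Let $m,r$ be positive integers, and let $Y$ satisfy
\begin{equation}\label{cond}
  \sqrt Y>16\,r^2\,H^r\,p^{m^2/(2\lambda r)}.
\end{equation}
Let $T\subseteq\{0,\ldots,H-1\}$. Suppose that for each $t\in T$ we have
$n_t\geq Y$ and are given integers $x_t,y_t$ with
$$x_t^2+n_ty_t^2=4p^m,\qquad p\nmid x_t.$$
Then, after changing the signs of some $y_t$, there are integer polynomials
$U,V$ of degree less than $r$, not both zero, such that
$$U(t)\,y_t=V(t)\,x_t\qquad\mbox{for all }t\in T.$$
Their coefficients can be taken to be at most $(4rp^{m/2}H^r)^{2r}$ in absolute
value.
\end{lemma}

\begin{proof}
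We may assume that $T$ is not empty. Then $-n_0$ is a non-zero square modulo
$p$, so $-n_0=\omega_0^2$ with $\omega_0\in\Z_p^\times$. Put
$$\omega(t)=\sum_{k\geq0}c_k\,p^{\lambda k}t^k,\qquad
  c_k=\omega_0\binom{1/2}{k}n_0^{-k}.$$
Since $p$ is odd, we have $c_k\in\Z_p$, and $\omega(t)^2=-n_t$. The two numbers
$x_t\pm\omega(t)y_t$ have product $4p^m$, and their sum is a $p$-adic unit. We
can therefore choose the sign of $y_t$ so that
\begin{equation}\label{approx}
  x_t\equiv\omega(t)\,y_t\pmod{p^m}.
\end{equation}

Let $M$ be the integer matrix with the rows
$$(x_t,\;x_tt,\;\ldots,\;x_tt^{r-1},\;y_t,\;y_tt,\;\ldots,\;y_tt^{r-1}),
  \qquad t\in T.$$
We claim that every $2r\times2r$ minor $\Delta$ of $M$ vanishes.

First we bound the $p$-adic valuation of $\Delta$. For $0\leq j<r$ we subtract
from the column $(x_tt^j)$ a $\Z_p$-linear combination of the last $r$ columns,
so that its entries become
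$$x_tt^j-\sum_{k<r-j}c_kp^{\lambda k}\,y_tt^{j+k}
 =(x_t-\omega(t)y_t)\,t^j+y_t\sum_{k\geq r-j}c_kp^{\lambda k}t^{j+k}.$$
By \eqref{approx} these entries have valuation at least $\min(m,\lambda(r-j))$.
Hence
\begin{equation}\label{padic}
  v_p(\Delta)\geq\sum_{k=1}^r\min(m,\lambda k)
  \geq mr-\int_0^{m/\lambda}(m-\lambda u)\,du=mr-\frac{m^2}{2\lambda}.
\end{equation}

Next we bound its size. We have $|x_t|\leq2p^{m/2}$ and
$|y_t|\leq2p^{m/2}/\sqrt Y$. Expanding the determinant and using \eqref{cond},
we get
$$|\Delta|\leq(2r)!\left(\frac{4p^m}{\sqrt Y}\right)^rH^{r(r-1)}
  \leq p^{mr}\left(\frac{16r^2H^r}{\sqrt Y}\right)^r<p^{mr-m^2/(2\lambda)}.$$
Together with \eqref{padic} this gives $\Delta=0$.

So $M$ has rank less than $2r$, which is also true if $|T|<2r$. By Cramer's
rule, $M$ has a non-zero kernel vector whose entries are zero or, up to sign,
minors of $M$. The entries of $M$ are at most $2p^{m/2}H^r$ in absolute value,
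so these minors are at most $(4rp^{m/2}H^r)^{2r}$. The kernel vector provides
the coefficients of $-V$ and $U$.
\end{proof}

\begin{remark}
The main term $p^{mr}$ cancels exactly between the two estimates for $\Delta$.
The loss $p^{m^2/(2\lambda)}$ does not depend on $r$, whereas the gain
$Y^{r/2}$ grows with $r$. This is why $p^m$ may exceed every fixed power of the
discriminant.
\end{remark}

\section{Using the large sieve}\label{secsieve}

We now show that the values of one polynomial can rarely yield a relation
between the ideals above $p$.

\begin{lemma}\label{lemsieve}
Let $0<\varepsilon<1/2$, let $X$ be large in terms of $\varepsilon$, and put
$L=\log X$. Assume that $p\leq X$ and $\exp(L^\varepsilon)\leq H\leq X$. Let
$\Phi\in\Z[W]$ satisfy $\deg\Phi\leq L$ and $\|\Phi\|\leq\exp(L^3)$. Let $T$ be
the set of $t\in\{0,\ldots,H-1\}$ with the following properties, where
$w_t=\sqrt{-n_t}$.
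\begin{enumerate}
\item $-n_t$ is a fundamental discriminant, and $\Phi(w_t)\neq0$.
\item The fractional ideal of $\Q(w_t)$ generated by $\Phi(w_t)/\Phi(-w_t)$ is
  non-trivial and involves only prime ideals above $p$.
\end{enumerate}
Then $|T|\leq H^{1-\varepsilon/49}$.
\end{lemma}

\begin{proof}
We may assume that $T$ is not empty.

{\em Step 1. Reduction to square values.}
Write $\Phi=\Phi_0\Phi_1$, where $\Phi_0$ is the greatest common divisor of
$\Phi(W)$ and $\Phi(-W)$ in $\Q[W]$. Then $\Phi_0(-W)=\pm\Phi_0(W)$, and
$\Phi_1(W)$ is coprime to $\Phi_1(-W)$. By (2) the polynomial $\Phi_1$ is not
constant. Write it as a rational multiple of $\Psi^e$, with $\Psi\in\Z[W]$
primitive and $e$ maximal. Then $\Psi$ divides $\Phi$ in $\Z[W]$, and
\begin{equation}\label{psi}
  \frac{\Phi(W)}{\Phi(-W)}=\pm\left(\frac{\Psi(W)}{\Psi(-W)}\right)^e.
\end{equation}
Since $e$ is maximal, $\Psi$ has a complex root $\xi$ of odd multiplicity.
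Since $\Psi(W)$ and $\Psi(-W)$ are coprime, we have $\Psi(0)\neq0$ and
$\Psi(-\xi)\neq0$. Define the integer polynomial $R$ by
$$R(-W^2)=\Psi(W)\Psi(-W).$$
Then $-\xi^2$ is a root of $R$ of odd multiplicity. Hence $R=R_1R_2^2$ with
integer polynomials $R_1,R_2$, where $R_1$ is non-constant and has no multiple
roots. We have $\deg R_1\leq L$, and \eqref{mignotte} gives
\begin{equation}\label{heights}
  \|\Psi\|\leq\exp(2L^3),\qquad\|R_1\|\leq\exp(5L^3).
\end{equation}

Let $t\in T$. The non-zero algebraic integer $\gamma=\Psi(w_t)$ has norm
$R(n_t)>0$. Let $s\neq p$ be a prime. If $s$ is inert, then $v_s(R(n_t))$ is
even. If $s$ splits, then by (2) and \eqref{psi} the number $\gamma$ has the
same valuation at both ideals above $s$, so $v_s(R(n_t))$ is again even. If $s$
ramifies and divides $R(n_t)$, then $s$ divides $n_t$, and so it divides
$R(0)=\Psi(0)^2$. We conclude that there is a squarefree positive integer $a_t$
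such that
\begin{equation}\label{square}
  a_t\mid n_t,\qquad a_t\mid\Psi(0),\qquad
  a_tR_1(n_t)\ \mbox{ or }\ pa_tR_1(n_t)\ \mbox{ is a square}.
\end{equation}

{\em Step 2. Small values of $a_t$.}
Fix an integer $b$ with $1\leq b\leq X^2$. We count the $t<H$ for which
$bR_1(n_t)$ is a square. By \eqref{heights} the resultant of $R_1$ and $R_1'$
is a non-zero integer of size $\exp(O(L^4))$. Let $P$ be the set of primes $s$
with $36L^2\leq s\leq\sqrt H$ which divide neither this resultant nor $2pb$. It
contains all but $O(L^4)$ of the primes up to $\sqrt H$.

For $s\in P$ the polynomial $bR_1$ is non-constant and has no multiple roots
modulo $s$. The map $t\mapsto n_t$ is a bijection modulo $s$. By \eqref{weil}
the number of classes $t\bmod s$ for which $bR_1(n_t)$ is a non-residue is
therefore at least
$$\frac{s-L-L\sqrt s}2\geq\frac s3.$$
We apply Lemma \ref{lemls} with $\rho(s)=\lceil s/3\rceil$. As
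$H\geq\exp(L^\varepsilon)$, we have $G\geq|P|/2\geq2H^{1/3}$. So there are at
most $H^{2/3}$ such $t$.

Put $Z=H^{1/6}$. By \eqref{square} there are at most $2ZH^{2/3}=2H^{5/6}$
elements $t\in T$ with $a_t\leq Z$.

{\em Step 3. Large values of $a_t$.}
Suppose that $a_t>Z$. Then $a_t$ has a divisor $a>Z$ which is either prime or
at most $Z^2$. Since $a\mid n_t$, the number $a$ is prime to $p$, and a given
$a$ occurs for at most $H/a+1$ values of $t$.

By \eqref{heights} the number $\nu$ of prime divisors of $\Psi(0)$ is at most
$L^4$. So the primes $a$ account for at most $L^4(H^{5/6}+1)$ values of $t$.
With $\theta=\varepsilon/8$, the remaining $a$ account for at most
$$\sum_{\substack{a\mid\Psi(0),\ a>Z\\ a\ {\rm squarefree}}}\frac{2H}a
  \leq\frac{2H}{Z^\theta}\prod_{s\mid\Psi(0)}(1+s^{\theta-1})
  \leq\frac{2H}{Z^\theta}\exp\left(\frac{\nu^\theta}\theta\right)
  \leq2H^{1-\varepsilon/48}\exp\left(\frac{8L^{\varepsilon/2}}\varepsilon\right)$$
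values. Here we used $\sum_{j=1}^{\nu}j^{\theta-1}\leq\nu^\theta/\theta$.

Since $\log H\geq L^\varepsilon$, the three contributions add up to at most
$H^{1-\varepsilon/49}$ for large $X$.
\end{proof}

\section{Fields with small exponent}\label{secproof}

\begin{proof}[Proof of Theorem \ref{th1}]
Put $L=\log X$. All estimates below hold once $X$ is large in terms of
$\varepsilon$ alone. By Lemma \ref{lemlinnik} we may discard at most $2X^{3/4}$
discriminants and assume that $|D|\geq X^{3/4}$ and that some odd prime
$p\leq L^4$ splits. We fix $p$ and the value $m=E(D)\leq\kappa L/\log L$. There
are at most $L^6$ pairs $(p,m)$, and each satisfies
\begin{equation}\label{mlogp}
  m\log p\leq4\kappa L.
\end{equation}

Let $r=\lceil128\kappa^2\rceil$, so that
$r\leq129\kappa^2\leq129L^{1-2\varepsilon}$. Let $\lambda$ be the largest
integer with $p^\lambda\leq X^{1-1/(16r)}$, and put
$H=\lfloor X/p^\lambda\rfloor+1$. Since
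$X^{1/(16r)}\geq\exp(L^\varepsilon)\geq2p$, we have
$$p^\lambda\geq X^{1/2},\qquad
  \exp(L^\varepsilon)\leq X^{1/(16r)}\leq H\leq X^{1/(8r)}.$$
From \eqref{mlogp} we get
$$p^{m^2/(2\lambda r)}=\exp\left(\frac{(m\log p)^2}{2r\lambda\log p}\right)
  \leq\exp\left(\frac{16\kappa^2L}r\right)\leq X^{1/8}.$$
The right hand side of \eqref{cond} is therefore at most $16r^2X^{1/4}$. So
\eqref{cond} holds with $Y=X^{3/4}$.

Fix $n_0$ prime to $p$ with $0<n_0<p^\lambda$. The discriminants under
consideration with $|D|\equiv n_0\bmod p^\lambda$ are the numbers $-n_t$, where
$t$ runs through some set $T\subseteq\{0,\ldots,H-1\}$. For $t\in T$ let
$(x_t+y_tw_t)/2$ generate the $m$-th power of a prime ideal $\idp_t$ above $p$.
Changing the sign of $y_t$ only replaces $\idp_t$ by its conjugate. By Lemma
\ref{lemsplit}(a) we can apply Lemma \ref{lemdet}, and we obtain polynomials
$U,V$. Put
$$\Phi(W)=p^{\lambda r}\left(U\left(-\frac{W^2+n_0}{p^\lambda}\right)
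  +W\,V\left(-\frac{W^2+n_0}{p^\lambda}\right)\right)\in\Z[W].$$
Then $\deg\Phi<2r\leq L$. Using $1+n_0\leq p^\lambda\leq X$ we also find
$$\|\Phi\|\leq2r\,X^r\,(4rp^{m/2}H^r)^{2r}=\exp(O(\kappa^3L))\leq\exp(L^3).$$

There are fewer than $r$ integers $t$ with $U(t)=V(t)=0$. For all other
$t\in T$ the pair $(U(t),V(t))$ is a non-zero rational multiple of $(x_t,y_t)$.
Hence $\Phi(w_t)$ is a non-zero rational multiple of $x_t+y_tw_t$, and
$\Phi(w_t)/\Phi(-w_t)$ generates $(\idp_t/\overline{\idp}_t)^m$. Lemma
\ref{lemsieve} now gives
$$|T|\leq r+H^{1-\varepsilon/49}\leq H^{1-\varepsilon/50}.$$

We sum over $n_0$ and use $p^\lambda H\leq2X$. Each pair $(p,m)$ contributes at
most $2XH^{-\varepsilon/50}\leq2X^{1-\varepsilon/(800r)}$ discriminants. The
total is at most
$$2X^{3/4}+2L^6X^{1-\varepsilon/(103200\,\kappa^2)}.$$
Since $X^{1/\kappa^2}\geq\exp(L^{2\varepsilon})$, this is at most
$X^{1-10^{-6}\varepsilon/\kappa^2}$.
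\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We apply Theorem \ref{th1} with $2\varepsilon/3$ in place of $\varepsilon$ and
with $\kappa=L^{1/2-2\varepsilon/3}$, where $L=\log X$. For large $X$ we have
$\kappa L/\log L\geq L^{3/2-\varepsilon}$, and the number of exceptions is at
most
$$X\exp\left(-\tfrac23\,10^{-6}\varepsilon L^{4\varepsilon/3}\right)
  \leq X\exp(-L^\varepsilon).$$
This is $o(X/\log X)$, which proves the statement on primes. Finally, take
$\varepsilon=1/4$ and $X=e^j$. The discriminants with $e^{j-1}<|D|\leq e^j$
contribute $O(j^{-5/4}+\exp(-j^{1/4}))$ to the series, so it converges.
\end{proof}

\begin{remark}
The exponent $3/2$ is the limit of Lemma \ref{lemdet}. If $H\geq2$ and
$Y,p^\lambda\leq X$, then \eqref{cond} forces $r\ll\log X$ and
$m^2\ll r(\log X)^2$.
\end{remark}

\section{Direct construction of fields with large exponent}\label{secdirect}

We construct fields in which three ideals above $3$, $5$ and $7$ satisfy two
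relations, and so generate an almost cyclic group. The exponents in these
relations come from the following lemma.

\begin{lemma}\label{lemtriple}
There are a constant $g_0$ and infinitely many triples $(a,b,c)$ of positive
integers with the following properties.
\begin{enumerate}
\item $a\equiv b\equiv c\equiv1\bmod12$.
\item The quotient of any two of $3^a,5^b,7^c$ is less than $4$.
\item The greatest common divisor of any two of $a,b,c$ is at most $g_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be a large integer. By the box principle there are at least $N/10^4-1$
positive integers $u\leq N$ for which $u\log3/\log5$ and $u\log3/\log7$ lie
within $1/100$ of integers $v$ and $w$. Put $(a,b,c)=(1+12u,1+12v,1+12w)$. Then
(1) holds, and (2) holds because $\frac73\cdot35^{12/100}<4$. The entries are
at most $13N$, and any two of them determine the triple.

It remains to count the triples which violate (3). We treat $(a,b)$, the other
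two pairs being similar. Let $J$ be a positive integer, and suppose that
$g=\gcd(a,b)$ satisfies $J<g\leq2J$. Then $(a',b')=(a,b)/g$ is a primitive
lattice point with positive entries in the parallelogram
$$0\leq a'\leq13N/J,\qquad|a'\log3-b'\log5|\leq2/J.$$
Order these points by slope. Consecutive ones form, together with the origin,
non-overlapping triangles of area at least $1/2$. So there are at most
$1+O(N/J^2)$ such points, and they give at most $J+O(N/J)$ pairs $(a,b)$.

Fix $\eta>0$. If $J>\eta N$, then $a'\leq13/\eta$. Since $\log3/\log5$ is
irrational, there are no such points once $N$ is large. We sum over
$J=g_0,2g_0,4g_0,\ldots$ and find that at most $2\eta N+O(N/g_0)$ triples have
$\gcd(a,b)>g_0$. For small $\eta$ and large $g_0$ we are left with $\gg N$
triples.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Take a triple from Lemma \ref{lemtriple}. Put $A=3^a$, $B=5^b$, $C=7^c$ and
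$$\delta=A^2+B^2+C^2-2AB-2BC-2CA.$$
By (2) there is a triangle with sides $\sqrt A,\sqrt B,\sqrt C$. By Heron's
formula $-\delta$ is $16$ times the square of its area, so $\delta<0$. Let $D$
be the discriminant of $K=\Q(\sqrt\delta)$.

By (1) we have $3\nmid B-C$, $5\nmid A-C$ and $7\nmid A-B$. Since
$\delta\equiv(B-C)^2\bmod3$, the prime $3$ splits in $K$. In the same way $5$
and $7$ split. The algebraic integers
$$\alpha=\frac{A+B-C+\sqrt\delta}2,\qquad\beta=\frac{A+C-B-\sqrt\delta}2$$
have norms $AB$ and $AC$, and each has trace prime to its norm. Moreover
$\alpha+\beta=A$. Hence
$$(\alpha)=\idp_1^a\idp_2^b,\qquad(\beta)=\idp_1^a\idp_3^c$$
with prime ideals $\idp_1,\idp_2,\idp_3$ above $3,5,7$.

Let $\Gamma\subseteq\Cl(D)$ be the group generated by these three ideals. It is
a quotient of
$$\Z^3/\langle(a,b,0),(a,0,c)\rangle,$$
which is the product of $\Z$ and a group of order $\gcd(ab,ac,bc)$. This order
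divides $\gcd(a,b)\gcd(a,c)\gcd(b,c)$. So (3) gives $|\Gamma|\leq g_0^3E(D)$.

On the other hand, consider the ideals $\idp_1^i\idp_2^j\idp_3^k$ with
$$0\leq i,j,k<\frac{\log(|D|/4)}{2\log105}.$$
By Lemma \ref{lemsplit}(b) they lie in distinct classes. Therefore
$$E(D)\geq\left(\frac{\log(|D|/4)}{2g_0\log105}\right)^3.$$

It remains to see that infinitely many fields occur. Let $S$ be the set of
places of $K$ above $3$, $5$, $7$ and $\infty$. Then $(\alpha/A,\beta/A)$ is a
solution of $x+y=1$ in $S$-units. In a fixed number field this equation has
only finitely many solutions \cite{Ev}. The norms $B/A$ and $C/A$ of the two
$S$-units determine $(a,b,c)$. So each field arises from only finitely many
triples.
\end{proof}

\end{document}
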